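\documentclass[11pt, oneside, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\mult}{mult}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
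\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\pibar}{\overline{\varpi}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vss}{\mathcal{V}^{\mathrm{ss}}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{I\!H}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\pa}{\mathsf{a}}
\newcommand{\pb}{\mathsf{b}}
\newcommand{\pc}{\mathsf{c}}
\newcommand{\pd}{\mathsf{d}}
\newcommand{\pp}{\mathsf{p}}

\title[The intersection cohomology of Coulomb branches]{Log-symplectic compactifications and the intersection cohomology of Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The universal centralizer is the Coulomb branch of a pure gauge theory, and B\u{a}libanu showed that it has a log-symplectic fiberwise compactification. We construct such a compactification for every Coulomb branch of Braverman, Finkelberg, and Nakajima, and we use it to bound the weights in intersection cohomology. For the quiver gauge theories attached to a symmetric Kac--Moody algebra, we deduce that the intersection cohomology is computed by the $q$-analogue of weight multiplicity. This proves the Braverman--Finkelberg conjecture on intersection cohomology stalks, in its Coulomb branch form, in every symmetric type. It follows that the corresponding Kostka--Foulkes polynomials have nonnegative coefficients.
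\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $G$ be a connected complex reductive group and let $\N$ be a finite-dimensional representation of $G$. Braverman, Finkelberg, and Nakajima \cite{BFN1} attach to this pair an affine Poisson variety $\M$, the \emph{Coulomb branch}. It carries an integrable system
\[\varpi:\M\longrightarrow\Sl\coloneqq\ft/W\]
whose general fiber is an algebraic torus.

When $G$ is simply connected and $\N=0$, this variety is the universal centralizer of the Langlands dual group \cite{BFM}. B\u{a}libanu \cite{Bal} closed up its fibers inside the wonderful compactification. She proved that the result is smooth and log-symplectic, and that it is the Proj of a Rees algebra of $\C[\M]$. Rees algebras of this kind exist for other Coulomb branches, as suggested in \cite[Remark 3.7]{BFN2}, but in general there is no wonderful compactification to control their geometry. We control it with the Poisson bracket instead. The following is proved as Theorem \ref{compactification}.

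\begin{theorem*}
Every Coulomb branch $\M$ is the complement of a divisor in a normal Poisson variety $\Mbar$ which is flat and projective over $\Sl$. In orbifold charts, the boundary is a normal crossing divisor across which the singularities are constant, and the Poisson structure is log-symplectic on the smooth locus.
\end{theorem*}

Our purpose in compactifying $\varpi$ is to compute intersection cohomology. Let $\mathfrak{g}$ be a symmetric Kac--Moody algebra with Weyl group $W_{\mathfrak g}$. For a dominant integral weight $\lambda$, the \emph{$q$-analogues of weight multiplicity}, or Kostka--Foulkes polynomials, are defined by
\[\sum_\mu K_{\lambda\mu}(q)\,e^\mu\coloneqq\frac{\sum_{w\in W_{\mathfrak g}}(-1)^{\ell(w)}e^{w(\lambda+\rho)-\rho}}{\prod_{\alpha>0}(1-qe^{-\alpha})^{\mult\alpha}}.\]
At $q=1$ this is the character of the irreducible module $V_\lambda$. To each weight $\mu=\lambda-v$, where $v$ is a sum of $|v|$ simple roots, corresponds a quiver gauge theory whose Coulomb branch $\M^\lambda_v$ has dimension $2|v|$.

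When $\mathfrak g$ has finite type and $\mu$ is dominant, $\M^\lambda_v$ is a transversal slice in the affine Grassmannian \cite{BFN2}, and its intersection cohomology is given by $K_{\lambda\mu}(q)$ by the theorem of Lusztig \cite{Lus} and Kato \cite{Kat}. Braverman and Finkelberg \cite{BF} conjectured the same formula in affine type, for slices defined through Uhlenbeck spaces, and verified it in a number of cases. The varieties $\M^\lambda_v$ were later proposed as the slices for an arbitrary symmetric $\mathfrak g$ \cite{BFN2,Fin}. Our main result, Theorem \ref{main}, proves the formula for all of them.

\begin{theorem*}
Let $\mathfrak g$ be any symmetric Kac--Moody algebra, and let $\mu=\lambda-v$ be a dominant weight of $V_\lambda$. Then $\M^\lambda_v$ has no intersection cohomology in odd degrees, and
\[\sum_j\dim\IH^{2j}(\M^\lambda_v)\,q^{|v|-j}=K_{\lambda\mu}(q).\]
For arbitrary $\mu\leq\lambda$, the weight polynomial of $\IH^*_c(\M^\lambda_v)$ is $q^{|v|}K_{\lambda\mu}(q)$.
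\end{theorem*}

In particular $K_{\lambda\mu}(q)$ has nonnegative coefficients whenever $\mu$ is a dominant weight of $V_\lambda$. These polynomials were studied for Kac--Moody algebras by Viswanath \cite{Vis}. Slofstra \cite{Slo} proved their positivity in affine type and obtained partial results in indefinite type. On the geometric side, Nakajima \cite{Nak} realized the weight spaces of $V_\lambda$ by hyperbolic restriction in affine type $A$, and the local geometry of Coulomb branches is studied in \cite{Bel,MW,Web}. To our knowledge the graded formula was not known in indefinite type, nor in general in affine type.

The proof sets two estimates against each other. The fibers of $\varpi$ are small, which bounds the weights of the central fiber from above. The compactification and Poincar\'e duality bound the weights of $\M$ from below. For quivers the two generating series are related by an Euler product, and the estimates force a product formula with integer exponents. We identify these integers with root and weight multiplicities through the Weyl--Kac formula. Factorization was used to compute intersection cohomology stalks in \cite{BFGM,BFG}, and the last step resembles Hausel's argument \cite{Hau} for Nakajima quiver varieties.

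\subsection*{Outline}
In Section \ref{branches} we collect the facts about Coulomb branches that we use. In Section \ref{relative} we construct $\Mbar$ and describe its boundary, and in Section \ref{weights} we derive the weight estimates. These three sections apply to any pair $(G,\N)$. In Section \ref{quivers} we specialize to quivers and prove the product formula. In Section \ref{weyl} we show that it has Weyl group symmetry and deduce the main theorem.

\section{Coulomb branches}
\label{branches}
Fix a maximal torus $T\subset G$ of dimension $n$, with Lie algebra $\ft$, Weyl group $W$, and coweight lattice $\Lambda$. Write $\Lambda^+$ for the dominant coweights, $\leq$ for the dominance order, and $W_\nu$ for the stabilizer of $\nu\in\Lambda$. The letter $\beta$ runs over all roots of $G$, and $\chi$ runs over the weights of $\N$ with multiplicity.

Let $\mathcal O=\C[[z]]$. The ring $\A=\C[\M]$ is the $G(\mathcal O)$-equivariant Borel--Moore homology of a space $\mathcal R$ lying over the affine Grassmannian $\Gr$ of $G$. The variety $\M$ is irreducible and normal of dimension $2n$, and its Poisson structure is symplectic on the smooth locus \cite[Section 6]{BFN1}.

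\subsection{Monopole operators}
Let $\K\coloneqq\bigoplus_{\nu\in\Lambda}\C(\ft)u^\nu$ be the group algebra of $\Lambda$ over $\C(\ft)$, with the bracket
\[\{fu^\nu,f'u^{\nu'}\}=(f\partial_\nu f'-f'\partial_{\nu'}f)\,u^{\nu+\nu'}.\]
The \emph{exponents} of an element of $\K$ are the coweights $\nu$ for which $u^\nu$ has nonzero coefficient. Define
\[r^\nu\coloneqq\prod_{\chi(\nu)<0}\chi^{-\chi(\nu)}\prod_{\beta(\nu)>0}\beta^{-\beta(\nu)}\;u^\nu
\qquad\text{and}\qquad
\Delta(\nu)\coloneqq\frac12\sum_\chi|\chi(\nu)|-\frac12\sum_\beta|\beta(\nu)|.\]
We use the following results from \cite[Sections 2, 3, 5, and 6]{BFN1}.

\begin{enumerate}[label=(C\arabic*),leftmargin=34pt,itemsep=3pt]
\item\label{C1} Pullback to the zero section, followed by localization to the $T$-fixed points $z^\nu\in\Gr$, embeds $\A$ as a Poisson subalgebra of $\K^W$ containing $\C[\Sl]$.

\item\label{C2} There are $\C[\Sl]$-linear maps $M_\nu:\C[\ft]^{W_\nu}\to\A$, for $\nu\in\Lambda^+$, such that $\A=\bigoplus_\nu\im M_\nu$ and
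\[M_\nu(f)=\sum_{\sigma\in W/W_\nu}\sigma(fr^\nu)+\big(\text{terms with exponents in $W\nu'$, for dominant $\nu'<\nu$}\big).\]
The homology of the part of $\mathcal R$ lying over a closed finite union of orbits $\Gr^\nu$ is the sum of the corresponding spaces $\im M_\nu$. There is no homology in odd degrees.

\item\label{C3} The algebra $\A$ is graded by the classes of the exponents in $\pi_1(G)$. It also has a $\frac12\Z$-grading, called the \emph{degree}. Linear functions on $\ft$ have degree $1$, the bracket has degree $-1$, and $M_\nu$ raises degrees by $\Delta(\nu)$.

\item\label{C4} Let $x\in\ft$, let $L$ be its centralizer in $G$, and let $\N^x\subset\N$ be its kernel. After inverting the roots and weights which do not vanish at $x$, the algebras $\A(G,\N)$ and $\A(L,\N^x)$ generate the same $\C[\ft]$-submodule of $\K$. So, over the open subset of $\ft/W_x$ where these roots and weights are nonzero, $\M(L,\N^x)$ is the pullback of $\M(G,\N)$ along the \'etale map to $\Sl$.
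\end{enumerate}

\subsection{Leading terms}
Let $l$ be the semisimple rank of $G$ and let $\zeta_1,\ldots,\zeta_{n-l}$ be a basis of the characters of $G$. Let $\mathcal H$ be the set consisting of these characters, the roots, and the nonzero weights of $\N$. The kernels of the elements of $\mathcal H$ will be called \emph{walls}. They cut $\Lambda_{\mathbb R}$ into a fan of strictly convex \emph{cones}, and $\Delta$ is linear on each cone.

If $\nu$ and $\nu'$ lie in a common cone, then $r^\nu r^{\nu'}=r^{\nu+\nu'}$. Moreover $\{r^\nu,r^{\nu'}\}=0$, because $\partial_\nu\log(r^{\nu'}/u^{\nu'})$ is a sum of terms $-\eta(\nu)\eta(\nu')/\eta$, over a family of roots and weights $\eta$ which depends only on the cone, and is therefore symmetric in $\nu$ and $\nu'$.

For any dominant $\nu$ and $\nu'$, property \ref{C2} shows that products and brackets of elements of $\im M_\nu$ and $\im M_{\nu'}$ lie in the sum of the spaces $\im M_{\nu''}$ with $\nu''\leq\nu+\nu'$. If $\nu$ and $\nu'$ lie in a common cone, then modulo the summands with $\nu''<\nu+\nu'$ we have
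\begin{equation}
\label{leading}
M_\nu(f)M_{\nu'}(f')\equiv M_{\nu+\nu'}(ff'),\qquad
\{M_\nu(f),M_{\nu'}(f')\}\equiv M_{\nu+\nu'}(f\partial_\nu f'-f'\partial_{\nu'}f).
\end{equation}

\section{The relative compactification of $\M$}
\label{relative}
In this section we build a flat family of Poisson varieties which plays the role of the Vinberg monoid, and we define $\Mbar$ as a torus quotient of this family. The construction extends that of \cite[Section 6]{Bal}, and it is an algebraic analogue of the non-abelian symplectic cut \cite{MT}.

\subsection{The Rees algebra}
Let $\beta_1,\ldots,\beta_l$ be the simple roots. Choose characters $\xi_1,\ldots,\xi_l$ of $T$ which are positive multiples of the fundamental weights and vanish on the center of the Lie algebra of $G$. Let $\xi_{l+1},\ldots,\xi_s$ be the characters $\pm\zeta_k$, and write $\xi=(\xi_1,\ldots,\xi_s)$. For $c\in\Z^s$ define
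\[\A_c\coloneqq\bigoplus_{\nu\in\Lambda^+,\ \xi(\nu)\leq c}\im M_\nu,\]
where the inequality is taken in each coordinate. This is a free $\C[\Sl]$-module of finite rank. By \ref{C2}, it consists exactly of the elements of $\A$ all of whose exponents satisfy $\xi(\nu)\leq c$. So this filtration is compatible with products and brackets, and we can define
\[\V\coloneqq\Spec\bigoplus_{c\in\Z^s}\A_c\,y^c,\qquad y^c=y_1^{c_1}\cdots y_s^{c_s}.\]
The $y_j$ are Casimir functions on $\V$. The grading by $c$ gives an action of $\T\coloneqq(\C^*)^s$, and the locus where no $y_j$ vanishes is $\M\times\T$.

\begin{lemma}
The algebra $\C[\V]$ is finitely generated, and it is free over $\C[\Sl][y_1,\ldots,y_s]$.
\end{lemma}
\begin{proof}
It is the direct sum of the spaces $\C[y]\,y^{\xi(\nu)}\im M_\nu$, so it is free. Let $\tau$ be a dominant cone. The algebra $\bigoplus_{\nu\in\tau}\C[\ft]^{W_\nu}r^\nu$ contains $\C[\Sl][\Lambda\cap\tau]$, and is contained in the finite extension $\C[\ft][\Lambda\cap\tau]$. It is therefore generated by finitely many elements $fr^\nu$. By \eqref{leading} and induction on the dominance order, the corresponding elements $y^{\xi(\nu)}M_\nu(f)$, for all $\tau$, generate $\C[\V]$ together with the $y_j$.
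\end{proof}

Fix a vector $\kappa\in\Z^s$ with positive entries such that $\kappa_j=\xi_j(\nu_0)$ for $j\leq l$, where $\nu_0\in\Lambda_{\mathbb R}$ is strictly dominant. These conditions define an open cone. By avoiding finitely many hyperplanes we may also assume the following.
\begin{enumerate}[label=(G\arabic*),leftmargin=34pt]
\item\label{G1} The vector $\kappa$ lies in no proper subspace spanned by $\T$-weights of a fixed finite set of homogeneous generators of $\C[\V]$.
\item\label{G2} No nonempty affine subspace $\{\nu\in\Lambda_{\mathbb R}\mid\xi_j(\nu)=\kappa_j\text{ for }j\in J\}$ is contained in a wall.
\end{enumerate}
Let $\Vss$ be the open set where some function of $\T$-weight $m\kappa$, with $m>0$, is nonzero. It contains $\M\times\T$, and by \ref{G1} the torus $\T$ acts on it with finite stabilizers.

\begin{definition}
The \emph{relative compactification} of $\M$ is the geometric quotient
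\[\Mbar\coloneqq\Vss/\,\T=\Proj\bigoplus_{m\geq0}\A_{m\kappa}.\]
We write $\pibar:\Mbar\to\Sl$ for its structure map. For $J\subset\{1,\ldots,s\}$, we write $D_J\subset\Mbar$ for the closed subset where $y_j=0$ for all $j\in J$.
\end{definition}

If $G$ is simply connected and $\N=0$, then $\Mbar$ is the compactified universal centralizer, by \cite[Section 6]{Bal}.

\subsection{Vector fields transverse to the boundary}
Fix an index $j$. For $a\in\A_c$, let $\tp_j(ay^c)\in\K$ be the sum of the terms of $a$ whose exponents satisfy $\xi_j(\nu)=c_j$, multiplied by $\prod_{k\neq j}y_k^{c_k}$. This defines a homomorphism of Poisson algebras
\[\tp_j:\C[\V]\longrightarrow\K[\,y_k^{\pm1}\mid k\neq j\,]\]
with kernel $y_j\C[\V]$. Let $E_j$ be the vector field generating the $j$-th factor of $\T$. Viewing $\xi_j$ as a linear function on $\ft$, we have $\{u^\nu,\xi_j\}=\xi_j(\nu)u^\nu$, and therefore
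\begin{equation}
\label{euler}
\tp_j(E_jb)=\{\tp_j(b),\xi_j\}\qquad\text{for all }b\in\C[\V].
\end{equation}
In other words, along the divisor $y_j=0$ the field $E_j$ has Hamiltonian $\xi_j$. The next lemma shows that this Hamiltonian is regular on the semistable locus.

\begin{lemma}
\label{regular}
Let $m>0$ and $c=m\kappa$. For each $b\in\A_cy^c$ there is an element $b'\in\A_cy^c$ such that $\tp_j(b')=\xi_j\cdot\tp_j(b)$.
\end{lemma}
\begin{proof}
If $j>l$, then $\xi_j\in\C[\Sl]$ and we take $b'=\xi_jb$. Suppose that $j\leq l$. Let $X\subset\Gr$ be the closed union of the orbits $\Gr^\nu$ with $\xi(\nu)\leq c$, and let $U\subset X$ be the open union of those with $\xi_j(\nu)=c_j$. Suppose that $\Gr^\nu\subset U$. Modulo the center, $m\nu_0-\nu$ is a nonnegative combination of the simple coroots other than the $j$-th. It follows that
\begin{equation}
\label{offwall}
\beta_j(\nu)\geq m\,\beta_j(\nu_0)>0.
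\end{equation}

Let $V$ be the irreducible representation of $G$ with highest weight $\xi_j$. For $[g]\in X$, the operator $z^{c_j}g^{-1}$ preserves $V[[z]]$. Let $\phi(g)\in\operatorname{End}V$ be its reduction modulo $z$. When $g=z^\nu$, this is the projection onto the weight spaces whose weight takes the value $c_j$ on $\nu$. Every weight of $V$ other than $\xi_j$ is at most $\xi_j-\beta_j$. So by \eqref{offwall} and the Cartan decomposition, $\phi(g)$ has rank one for all $[g]\in U$.

The kernel of $\phi(g)$ depends only on $[g]$, and the quotients $V/\ker\phi(g)$ form a $G(\mathcal O)$-equivariant line bundle on $U$. At any fixed point $z^\nu\in U$ with $\xi_j(\nu)=c_j$, its fiber has weight $\xi_j$.

By \ref{C2}, restriction maps $\A_c$ onto the homology of the part of $\mathcal R$ lying over $U$. Choose $b'$ whose restriction is the cap product of the restriction of $b$ with the first Chern class of this line bundle. Under localization, this cap product multiplies the coefficient of $u^\nu$ by the weight of the fiber at $z^\nu$. Therefore $\tp_j(b')=\xi_j\cdot\tp_j(b)$.
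\end{proof}

\begin{proposition}
\label{fields}
Each point $p\in\Vss$ has a neighborhood with regular vector fields $\theta_1,\ldots,\theta_s$ such that $\theta_j(y_k)=\delta_{jk}$. Consequently, near $p$ the map $y:\Vss\to\C^s$ is analytically isomorphic to the projection of a product.
\end{proposition}
\begin{proof}
If $y_j(p)\neq0$, take $\theta_j=E_j/y_j$. Otherwise choose $b$ of weight $m\kappa$ with $b(p)\neq0$. Then $\tp_j(b)\neq0$, so $\tp_j$ extends to $\C[\V][b^{-1}]$, with kernel generated by $y_j$. By Lemma \ref{regular} it sends $h=b'/b$ to $\xi_j$. By \eqref{euler}, the derivation $E_j-\{\,\cdot\,,h\}$ takes values in the ideal generated by $y_j$. Therefore
\[\theta_j\coloneqq y_j^{-1}\big(E_j-\{\,\cdot\,,h\}\big)\]
is regular near $p$. Since the $y_k$ are Casimirs, $\theta_j(y_k)=\delta_{jk}$. Composing the local flows of $\theta_1,\ldots,\theta_s$ gives the product decomposition.
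\end{proof}

\subsection{The log-symplectic structure}
Let $p\in\Vss$ have stabilizer $\Gamma$. By Luna's slice theorem there is a $\Gamma$-stable affine subvariety $\Sigma$ through $p$ such that the maps $\T\times\Sigma\to\Vss$ and $\Sigma/\Gamma\to\Mbar$ are \'etale. We call $\Sigma$ an \emph{orbifold chart} at $p$. The Poisson structure of $\V$ is $\T$-invariant, so it descends to $\Sigma$ and to $\Mbar$.

\begin{theorem}
\label{compactification}
The variety $\Mbar$ is a normal Poisson variety, flat and projective over $\Sl$, and $\M$ is the complement of the divisor $y_1\cdots y_s=0$. Let $\Sigma$ be an orbifold chart at $p$, and let $J=\{j\mid y_j(p)=0\}$.
\begin{enumerate}
\item There is an isomorphism of analytic germs $(\Sigma,p)\cong(\C^J,0)\times Y$ under which the functions $y_j$, $j\in J$, are the coordinates on $\C^J$. In particular, $(\Sigma,p)$ is isomorphic to a germ of $\M$.
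\item On the smooth locus of $\Sigma$, the Poisson structure is log-symplectic with respect to the divisor $y_1\cdots y_s=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The map $\pibar$ is projective because $\A_0=\C[\Sl]$, and flat because each $\A_{m\kappa}$ is free.

(1) Pull back $\theta_j$ to $\T\times\Sigma$, and write its restriction to $\{1\}\times\Sigma$ as $\theta_j'+\sum_kg_{jk}E_k$, with $\theta'_j$ a vector field on $\Sigma$. Then $\theta'_j(y_k)=\delta_{jk}-g_{jk}y_k$, and for $j,k\in J$ this matrix is invertible at $p$. Multiplying by its inverse and integrating gives the product decomposition. Away from the boundary $\T$ acts freely, so there $\Sigma$ is \'etale over $\M$. This proves the last assertion of (1), and shows that $\Mbar$ is normal.

(2) Work on the smooth locus, where by (1) the boundary has normal crossings. A logarithmic vector field $\theta$ on $\Sigma$ lifts uniquely to an invariant vector field on $\T\times\Sigma$ which annihilates all the $y_j$, namely $\theta-\sum_j(\theta(y_j)/y_j)E_j$. This identifies the log-tangent bundle of $\Sigma$ with the relative tangent bundle of $y:\Vss\to\C^s$. So we must show that the Poisson bivector is nondegenerate along the fibers of $y$.

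Its Pfaffian is a section of a line bundle, so it is enough to check this in codimension one. On $\M\times\T$ it holds because $\M$ is symplectic on its smooth locus. The homomorphism $\tp_j$ shows that the divisor $y_j=0$ is irreducible. It also gives a dominant Poisson map from an open subset of $\ft\times\Spec\C[\Lambda]\times(\C^*)^{s-1}$ to this divisor. Both have dimension $2n+s-1$, so the bivector has rank $2n$ at the generic point of the divisor.
\end{proof}

\begin{remark}
If $\M$ is smooth, then $\Mbar$ is a log-symplectic orbifold. In general $\M$ has symplectic singularities \cite{Bel}, so $\Mbar$ together with its reduced boundary is a log canonical pair with trivial log canonical class. We will not need this.
\end{remark}

\section{Weights in intersection cohomology}
\label{weights}
In this section we prove the two weight estimates. We normalize the intersection complex $\IC_X$ of a variety $X$ to be $\mathbb Q$, in degree and weight $0$, on the smooth locus, and we view it as a complex of Hodge modules \cite{Sai}. For a locally closed subset $Z\subset X$, define the \emph{weight polynomial}
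\[[Z]\coloneqq\sum_{i,k}(-1)^i\dim\gr^W_kH^i_c(Z,\IC_X)\;t^k,\qquad q\coloneqq t^2.\]
It is additive in $Z$. We use three standard facts. First, $H^i_c(Z,\IC_X)$ has weights at most $i$. Second, for $m>0$ the support of $\mathcal H^m(\IC_X)$ has codimension greater than $m$. Third, if an action of $\C^*$ contracts a variety onto its fixed locus, then an equivariant complex has the same cohomology as its restriction to that locus \cite{Spr}.

\subsection{The dimension of the fibers}
For $y\in\C^s$, let $\M_y$ be the fiber of $\V$ over $y$. It is a Poisson scheme over $\Sl$, and it is isomorphic to $\M$ when $y\in\T$.

\begin{lemma}
\label{half}
Let $X\subset\M_y$ be a closed Poisson subvariety. Then every fiber of $X\to\Sl$ has dimension at most $\frac12\dim X$.
\end{lemma}
\begin{proof}
The function $\|\nu\|\coloneqq\sum_{\eta\in\mathcal H}|\eta(\nu)|$ is convex and $W$-invariant. Because $\mathcal H$ contains the roots, it is strictly increasing for the dominance order on $\Lambda^+$. Also, $\|\nu+\nu'\|=\|\nu\|+\|\nu'\|$ exactly when $\nu$ and $\nu'$ lie in a common cone.

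Filter $\C[\M_y]$ by giving the image of $y^{\xi(\nu)}\im M_\nu$ degree $\|\nu\|$. By \eqref{leading}, the associated graded Poisson algebra is
\[\mathcal B=\bigoplus_{\nu\in\Lambda^+}\C[\ft]^{W_\nu}r^\nu.\]
Products and brackets in $\mathcal B$ are computed in $\K$ when the two coweights lie in a common cone, and they are zero otherwise. Let $X_0\subset\Spec\mathcal B$ be the Poisson subvariety cut out by the associated graded of the ideal of $X$. Passing to the associated graded preserves dimension. So $\dim X_0=\dim X$, and each fiber of $X$ has dimension at most that of the corresponding fiber of $X_0$. It is therefore enough to treat $X_0$.

For a dominant cone $\tau$, let $O_\tau$ be the locus where $fr^\nu=0$ for all $\nu\notin\tau$, and where $r^\nu\neq0$ for $\nu$ in the relative interior of $\tau$. These loci cover $\Spec\mathcal B$. Indeed, $fr^\nu$ satisfies a monic equation whose lower coefficients are divisible by $r^\nu$, so it vanishes wherever $r^\nu$ does. Moreover, the coweights $\nu$ for which $r^\nu$ is nonzero at a given point are closed under addition, and any two of them lie in a common cone.

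Each $O_\tau$ is a locally closed Poisson subvariety, and
\[O_\tau=\ft/W_\tau\times\Spec\C[\Lambda\cap\mathbb R\tau],\qquad\{r^\nu,f\}=(\partial_\nu f)\,r^\nu,\]
where $W_\tau$ is the pointwise stabilizer of $\tau$. The Hamiltonian flows on $O_\tau$ include the translations of the first factor by $\C\tau$ and all translations of the torus factor. So if $X_0$ meets $O_\tau$, then $\dim X_0\geq2\dim\tau$. On the other hand, the fibers of $O_\tau\to\Sl$ have dimension $\dim\tau$.
\end{proof}

\begin{lemma}
\label{degrees}
Let $J\subset\{1,\ldots,s\}$ have $k$ elements.
\begin{enumerate}
\item The variety $D_J$ is empty or of pure dimension $2n-k$, and the restriction of $\IC_{\Mbar}$ to $D_J$ is $\IC_{D_J}$.
\item Let $Z\subset D_J\cap\pibar^{-1}(0)$ be locally closed. Then $H^i_c(Z,\IC_{\Mbar})=0$ for $i>2(n-k)$. If $\dim Z<n-k$, this also holds for $i=2(n-k)$.
\end{enumerate}
\end{lemma}
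\begin{proof}
(1) The analogous statement holds in each orbifold chart $\Sigma$, by Theorem \ref{compactification}. The intersection complex of a quotient by a finite group is the invariant part of the direct image of the intersection complex, so the statement descends to the underlying complexes on $\Mbar$. At the generic points of $D_J$ the variety $\Mbar$ has quotient singularities, so there both sides are the constant Hodge module. They therefore agree as Hodge modules.

(2) By stratifying $Z$ and enlarging $J$, we may assume that $y_j\neq0$ on $Z$ for all $j\notin J$. Let $y\in\C^s$ have coordinates $0$ for $j\in J$ and $1$ otherwise, and let $\M_y^{\mathrm{ss}}=\M_y\cap\Vss$. Then $Z$ lies in the quotient of $\M_y^{\mathrm{ss}}$ by the stabilizer of $y$. This is a torus of dimension $k$ which acts with finite stabilizers and preserves the fibers over $\Sl$.

By Proposition \ref{fields}, the stalk of $\IC_{\Mbar}$ at the image of $p\in\M_y^{\mathrm{ss}}$ is a direct summand of the stalk of $\IC_{\M_y^{\mathrm{ss}}}$ at $p$. The support of $\mathcal H^m(\IC_{\M_y^{\mathrm{ss}}})$ is preserved by the local flow of every vector field, so its closure in $\M_y$ is a Poisson subvariety. It has dimension $2n$ if $m=0$, and at most $2n-m-1$ if $m>0$.

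By Lemma \ref{half}, the support of $\mathcal H^m(\IC_{\Mbar})$ in $Z$ therefore has dimension at most $n-k$ if $m=0$, and at most $n-k-\frac12(m+1)$ if $m>0$. So $H^i_c(Z,\mathcal H^m(\IC_{\Mbar}))$ vanishes for $i+m>2(n-k)$. It also vanishes for $i+m=2(n-k)$, unless $m=0$ and $\dim Z=n-k$.
\end{proof}

\subsection{The weight estimates}

\begin{theorem}
\label{estimates}
Let $\M$ be a Coulomb branch of dimension $2n$.
\begin{enumerate}
\item The polynomial $[\varpi^{-1}(0)]$ has degree at most $2n$ in $t$.
\item The polynomial $[\M]$ is divisible by $t^{2n}$.
\item If $\Delta\geq0$ and the zero set of $\Delta$ in $\Lambda_{\mathbb R}$ has empty interior, then $[\M]$ is divisible by $t^{2n+1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Apply Lemma \ref{degrees} with $J=\varnothing$ and $Z=\varpi^{-1}(0)$.

(2) Let $U\subset\Mbar$ be any open set containing $\M$. By Lemma \ref{degrees}(1) and inclusion--exclusion,
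\begin{equation}
\label{inclusion}
[\M]=\sum_J(-1)^{|J|}\,[D_J\cap U],
\end{equation}
where $[D_J\cap U]$ is the weight polynomial of $\IH^*_c(D_J\cap U)$.

Take $U=\Mbar$ and let $k=|J|$. The degree grading defines an action of $\C^*$ on $D_J$ which contracts $\Sl$ to $0$. Since $\pibar$ is proper,
\[\IH^*(D_J)\cong H^*(D_J\cap\pibar^{-1}(0),\IC_{\Mbar}).\]
The fiber is compact, so by Lemma \ref{degrees}(2) this has weights at most $2(n-k)$. By Poincar\'e duality, $\IH^*_c(D_J)$ has weights at least
\[2(2n-k)-2(n-k)=2n.\]

(3) Now the algebra $\bigoplus_m\A_{m\kappa}$ has only nonnegative degrees. Let $R$ be its part of degree $0$, and let $U\subset\Mbar$ be the open set where some element of $R\cap\A_{m\kappa}$, with $m>0$, is nonzero. Since $1\in\A_\kappa$ has degree $0$, the set $U$ contains $\M$. The action of $\C^*$ contracts $U$ onto the projective variety $Z=\Proj R\subset\pibar^{-1}(0)$, and therefore
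\[\IH^*(D_J\cap U)\cong H^*(D_J\cap Z,\IC_{\Mbar}).\]

The $m$-th graded piece of the homogeneous coordinate ring of $D_J\cap Z$ has a basis indexed by the dominant coweights $\nu$ such that
\[\xi(\nu)\leq m\kappa,\qquad\xi_j(\nu)=m\kappa_j\text{ for }j\in J,\qquad\Delta(\nu)=0.\]
The equations indexed by $J$ define an affine space which is empty or of dimension $n-k$. By hypothesis the zero set of $\Delta$ lies in the union of the walls, and by \ref{G2} no wall contains this affine space. The number of such $\nu$ is therefore $O(m^{n-k-1})$, and it is zero if $k\geq n$. So $D_J\cap Z$ is empty or has dimension less than $n-k$.

By Lemma \ref{degrees}(2), the weights of $\IH^*(D_J\cap U)$ are less than $2(n-k)$. The claim follows from Poincar\'e duality and \eqref{inclusion}.
\end{proof}

We will also need the following standard observation.

\begin{lemma}
\label{torus}
Suppose that a torus $H$ acts on $X$, with finite stabilizers on an invariant locally closed subset $Z$. Then $[Z]$ is divisible by $(q-1)^{\dim H}$.
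\end{lemma}
\begin{proof}
After stratifying we may assume that $Z=H/\Gamma\times Z'$, with $\Gamma$ finite. The pullback of $\IC_X$ to $H\times Z'$ is the external product of $\mathbb Q_H$ with the restriction of $\IC_X$ to $Z'$. Since $\Gamma$ acts trivially on $H_c^*(H)$, we obtain $H^*_c(Z,\IC_X)=H^*_c(H)\otimes H^*_c(Z',\IC_X)^\Gamma$.
\end{proof}

\section{Quiver gauge theories}
\label{quivers}
In this section we combine Theorem \ref{estimates} with factorization. Let $Q$ be a finite quiver without loops, with vertex set $I$ and with $h_{ii'}$ edges between the vertices $i$ and $i'$. Let $\math{g}$ be the Kac--Moody algebra with Cartan matrix $(2\delta_{ii'}-h_{ii'})$, simple roots $\alpha_i$, and simple reflections $s_i$. Every symmetric Kac--Moody algebra arises in this way.

Fix a dominant integral weight $\lambda$ and an element $v=\sum v_i\alpha_i$ with $v_i\in\Z_{\geq0}$. Put $|v|=\sum v_i$ and $\mu=\lambda-v$, and write $\lambda_i$ and $\mu_i$ for the values of $\lambda$ and $\mu$ on the simple coroots. We define $\M^\lambda_v$ to be the Coulomb branch of
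\[G=\prod_iGL(v_i),\qquad\N=\bigoplus_{i\to i'}\Hom(\C^{v_i},\C^{v_{i'}})\oplus\bigoplus_i\Hom(\C^{\lambda_i},\C^{v_i}).\]
Let $w_{i,a}$ be the standard coordinates on $\ft$, so that $\Sl$ is the space of $I$-colored effective divisors of degree $v$ on $\C$. Write
\[Z^\lambda_v\coloneqq\varpi^{-1}(0)\subset\M^\lambda_v\]
for the central fiber. The grading by $\pi_1(G)$ gives an action of $(\C^*)^I$ on $\M^\lambda_v$ which preserves the fibers of $\varpi$.

When $\lambda=0$, the central coweight $\nu_1=(1,\ldots,1)$ acts trivially on $\N$. Then $u^{\nu_1}$ is a unit of $\A$, of weight $v$ for $(\C^*)^I$. The derivation $u^{-\nu_1}\{u^{\nu_1},\cdot\,\}$ preserves each $\A_c$ and lowers degrees. So it integrates to an action of $\C$ on $\M^0_v$, which lifts the translation of divisors.

\subsection{The product formula}
Define the generating series
\[\mathbf P_\lambda\coloneqq\sum_vq^{-|v|}[\M^\lambda_v]\,e^{-v}\qquad\text{and}\qquad\mathbf F_\lambda\coloneqq\sum_vq^{-|v|}[Z^\lambda_v]\,e^{-v}.\]
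Both have constant term $1$. Let
\[\Exp\Big(\sum n_{k,v}t^ke^{-v}\Big)\coloneqq\prod(1-t^ke^{-v})^{-n_{k,v}}\]
be the plethystic exponential, and let $\Log$ be its inverse.

\begin{lemma}
\label{factorization}
We have $\mathbf P_\lambda=\mathbf F_\lambda\cdot\Exp\big((q-1)\Log\mathbf F_0\big)$.
\end{lemma}
\begin{proof}
Stratify $\Sl$ by multiplicities. A stratum consists of the divisors with multiplicity $v^0$ at the origin, and with nonzero multiplicities $v^1,\ldots,v^r$ at distinct points of $\C^*$. Along this stratum, \ref{C4} identifies $\M^\lambda_v$ \'etale locally over $\Sl$ with
\[\M^\lambda_{v^0}\times\M^0_{v^1}\times\cdots\times\M^0_{v^r}.\]
The identification is an equality inside $\K$, so it is compatible with permuting equal factors. Using translations on the unframed factors, we see that the preimage of the stratum is the quotient of
\[\operatorname{Conf}_r(\C^*)\times Z^\lambda_{v^0}\times Z^0_{v^1}\times\cdots\times Z^0_{v^r}\]
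by the permutations of points of equal multiplicity. The intersection complex pulls back, equivariantly, to the external product of the constant sheaf with the restricted intersection complexes of the factors.

The sum over all strata is now given by the standard formula for configuration spaces with labels \cite{Get,GLM}. For a variety $X$ and labels with generating series $\mathbf F$, the labelled configurations in $X$ have generating series $\Exp([X]\Log\mathbf F)$. Here $X=\C^*$ and $[X]=q-1$. The substitution $e^{-v}\mapsto q^{-|v|}e^{-v}$ commutes with $\Exp$, so it does not affect the identity.
\end{proof}

\begin{proposition}
\label{product}
There are integers $m_v$ and $c_\lambda(v)$ such that
\[\mathbf P_\lambda=\Big(\sum_vc_\lambda(v)e^{-v}\Big)\prod_{v\neq0}\left(\frac{1-e^{-v}}{1-qe^{-v}}\right)^{m_v}.\]
They are determined by
\begin{equation}
\label{integers}
c_\lambda(v)=[Z^\lambda_v]\Big|_{t=1}\qquad\text{and}\qquad\sum_{k\mid v}m_{v/k}=\frac{[Z^0_v]}{q-1}\bigg|_{t=1}.
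\end{equation}
\end{proposition}
\begin{proof}
By Theorem \ref{estimates}, the coefficients of $\mathbf P_\lambda$ lie in $\Z[t]$ and those of $\mathbf F_\lambda$ lie in $\Z[t^{-1}]$. The same is then true of their inverses and of their plethystic logarithms. Lemma \ref{factorization} gives
\[\Log\mathbf P_0=q\Log\mathbf F_0\qquad\text{and}\qquad\mathbf P_\lambda/\mathbf P_0=\mathbf F_\lambda/\mathbf F_0.\]
The two sides of the second identity have coefficients in $\Z[t]\cap\Z[t^{-1}]=\Z$. We call them $c_\lambda(v)$.

The first identity shows that the coefficients of $\Log\mathbf P_0$ are polynomials in $t$ of degree at most $2$. For $v\neq0$, the unit $u^{\nu_1}$ shows that the diagonal $\C^*\subset(\C^*)^I$ acts on $\M^0_v$ with finite stabilizers. So by Lemma \ref{torus} we have $\mathbf P_0\equiv1$ modulo $t^2-1$. The ideal generated by $t^2-1$ is preserved by the substitutions $t\mapsto t^k$, so it contains the coefficients of $\Log\mathbf P_0$. Therefore
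\[\Log\mathbf P_0=(q-1)\sum_vm_ve^{-v}\]
for some integers $m_v$, which proves the product formula.

Finally, $\mathbf F_0=\Exp\big((1-q^{-1})\sum m_ve^{-v}\big)$, and so
\[\mathbf F_0\equiv1+(q-1)\sum_{v\neq0}\sum_{k\geq1}m_ve^{-kv}\pmod{(q-1)^2}.\]
This gives both formulas in \eqref{integers}.
\end{proof}

\subsection{Dominant weights}
The next lemma rests on a quadratic identity from the theory of quiver representations \cite{Kac1}. A classification of the conical quiver Coulomb branches is given in \cite{MW}.

\begin{lemma}
\label{dominant}
Suppose that $\mu=\lambda-v$ is dominant and that $v\neq0$.
\begin{enumerate}
\item The coefficient of $e^{-v}$ in $\mathbf P_\lambda$ vanishes at $t=0$.
\item If $\mu$ is a weight of $V_\lambda$, then the degree grading contracts $\M^\lambda_v$ to a point.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\Delta$ is linear on each chamber of the arrangement formed by all coordinate hyperplanes and all diagonals in $\Lambda_{\mathbb R}=\mathbb R^{|v|}$. Each chamber is spanned by vectors $\pm1_S$, where $1_S$ is the indicator vector of a set of coordinates. Suppose that $S$ contains $x_iv_i$ coordinates of color $i$, where $0\leq x_i\leq1$. Then
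\begin{align*}
2\Delta(\pm1_S)&=\sum_i\lambda_iv_ix_i+\sum_{i\to i'}v_iv_{i'}\big(x_i(1-x_{i'})+x_{i'}(1-x_i)\big)-2\sum_iv_i^2x_i(1-x_i)\\
&=\sum_iv_i\big(\lambda_ix_i^2+\mu_ix_i(1-x_i)\big)+\sum_{i\to i'}v_iv_{i'}(x_i-x_{i'})^2.
\end{align*}
So $\Delta\geq0$. When $S$ is a single coordinate of color $i$, this expression equals $\mu_i+2>0$. Every chamber has an edge of this form, so the zero set of $\Delta$ has empty interior. Part (1) now follows from Theorem \ref{estimates}(3).

If $\mu$ is a weight of $V_\lambda$, then each connected component of the support of $v$ contains a vertex with $\lambda_i>0$ \cite[Proposition 11.2]{Kac2}. The expression above then vanishes only when $S$ is empty. So $\Delta(\nu)>0$ for all $\nu\neq0$, and (2) follows from \ref{C2} and \ref{C3}.
\end{proof}

\section{The Weyl group symmetry}
\label{weyl}
It remains to identify the integers in Proposition \ref{product}. We will show that they are invariant under simple reflections, by constructing isomorphisms between pieces of different central fibers.

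\subsection{Two additive group actions}
Fix a vertex $i$, and put
\[k=v_i,\qquad d=\lambda_i+\sum_{i'\neq i}h_{ii'}v_{i'}.\]
Let $v'$ be obtained from $v$ by replacing $k$ with $k'=d-k$, so that $s_i(\lambda-v)=\lambda-v'$. Write $w_a=w_{i,a}$, let $\epsilon_a$ be the coweight dual to this coordinate, and let $u_a=u^{\epsilon_a}$. Consider the polynomials
\begin{align*}
\pa(z)&=\prod_a(z-w_a),&\pp(z)&=z^{\lambda_i}\prod_{i'\neq i}\prod_b(z-w_{i',b})^{h_{ii'}},\\
\pb(z)&=\sum_ar^{\epsilon_a}\prod_{a'\neq a}(z-w_{a'}),&\pc(z)&=\pm\sum_ar^{-\epsilon_a}\prod_{a'\neq a}(z-w_{a'}).
\end{align*}
Their coefficients lie in $\A$ by \ref{C2}, because the coweights $\pm\epsilon_a$ are minuscule. The coefficients of $\pb$ and $\pc$ have weights $\alpha_i$ and $-\alpha_i$ for $(\C^*)^I$. With the appropriate choice of sign,
\begin{equation}
\label{values}
\pb(w_a)=\pp_+(w_a)\,u_a\qquad\text{and}\qquad\pc(w_a)=-\pp_-(w_a)\,u_a^{-1},
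\end{equation}
where $\pp=\pp_+\pp_-$ is a factorization which depends on the orientation of $Q$ but not on $k$. It follows that the monic polynomial $\pa$ divides $\pp+\pb\pc$. So there is a polynomial $\pd\in\A[z]$ with
\begin{equation}
\label{determinant}
\pa\pd-\pb\pc=\pp.
\end{equation}

Let $f^+$ and $f^-$ be the coefficients of $z^{k-1}$ in $\pb$ and $\pc$, and define derivations of $\A$ by
\[\delta^+=\{\,\cdot\,,f^+\}\qquad\text{and}\qquad\delta^-=\{f^-,\cdot\,\}.\]
They annihilate the coordinates $w_{i',b}$ of the other colors. Derivations of this kind were integrated in \cite[Appendix A]{BFN3}, and we include a proof of what we need.

\begin{lemma}
\label{flows}
The derivations $\delta^\pm$ are locally nilpotent. If $k>d/2$, then
\[\delta^+(\pa,\pb,\pc,\pd)=(\pb,0,\pd,0)\qquad\text{and}\qquad\delta^-(\pa,\pb,\pc,\pd)=(\pc,\pd,0,0).\]
\end{lemma}
\begin{proof}
We may assume that $k>0$. We treat $\delta^+$, since the argument for $\delta^-$ is symmetric.

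Put $e=\Delta(\epsilon_1)=\frac d2-k+1$, so that $\delta^+$ has degree $e-1$. Let $g\in\A$ be homogeneous. Each exponent of $(\delta^+)^pg$ is the sum of an exponent of $g$ and a coweight $\nu=\sum_a\nu_a\epsilon_a$ with $\nu_a\geq0$ and $\sum_a\nu_a=p$. For such a coweight
\[\Delta(\nu)=\frac{dp}2-\sum_{a<a'}|\nu_a-\nu_{a'}|\geq pe.\]
Since $\Delta$ is Lipschitz, \ref{C2} and \ref{C3} show that if $(\delta^+)^pg\neq0$, then its degree is at least $pe-C$, for a constant $C$ independent of $p$. But its degree is $\deg g+p(e-1)$. So it vanishes for large $p$.

By \eqref{values}, the functions $b_a=\pb(w_a)$ satisfy $\{b_a,b_{a'}\}=0$ and $\{b_a,w_{a'}\}=\delta_{aa'}b_a$. Let $\ell_a(z)$ be the Lagrange interpolation polynomials for the points $w_a$, so that $\pb=\sum b_a\ell_a$ and $f^+=\sum b_a/\pa'(w_a)$. In the coordinates $(w_a,b_a)$ we have
\[\frac{\partial\pb}{\partial b_a}=\ell_a\qquad\text{and}\qquad\frac{\partial\pb}{\partial w_a}=-\pb'(w_a)\,\ell_a.\]
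These are proportional, so the coefficients of $\pb$ commute with each other, and $\delta^+\pb=0$. Also
\[\delta^+\pa(z)=\sum_a\frac{b_a}{\pa'(w_a)}\,\frac{\pa(z)}{z-w_a}=\pb(z).\]
Applying $\delta^+$ to \eqref{determinant} now gives $\pb\cdot(\pd-\delta^+\pc)=-\pa\cdot\delta^+\pd$. The polynomials $\pa$ and $\pb$ are coprime over the function field, so $\pa$ divides $\pd-\delta^+\pc$. If $k>d/2$, then \eqref{determinant} shows that $\pd$, like $\pc$, has degree less than $k$. Therefore $\delta^+\pc=\pd$ and $\delta^+\pd=0$.
\end{proof}

Let $Y_v\subset Z^\lambda_v$ be the closed subset where $\pb=\pc=0$.

\begin{proposition}
\label{reflection}
If $k>d$, then $Y_v$ is empty. If $0\leq k\leq d$, then $[Y_v]=[Y_{v'}]$.
\end{proposition}
\begin{proof}
On $Y_v$ we have $\pa=z^k$ and $\pp=z^d$. By \eqref{determinant} this forces $k\leq d$ and $\pd=z^{k'}$. By symmetry we may assume that $k>k'\geq0$.

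By Lemma \ref{flows}, the time-one flows of $\delta^+$ and $\delta^-$ are automorphisms of $\M^\lambda_v$. Applying them in this order transforms the values of $(\pa,\pb,\pc,\pd)$ by
\[(z^k,0,0,z^{k'})\longmapsto(z^k,0,z^{k'},z^{k'})\longmapsto(z^k+z^{k'},z^{k'},z^{k'},z^{k'}).\]
So their composition maps $Y_v$ onto the subset $Y'$ where the coordinates of the other colors vanish and
\[\pa=z^{k'}(z^{k-k'}+1),\qquad\pb=\pc=z^{k'}.\]
In particular $[Y_v]=[Y']$.

The set $Y'$ lies over the divisor which has multiplicity $v'$ at the origin, and a simple point of color $i$ at each root of $z^{k-k'}+1$. Near this divisor, \ref{C4} identifies $\M^\lambda_v$ with
\[\M^\lambda_{v'}\times(\C\times\C^*)^{k-k'}.\]
By \eqref{values}, the polynomials $\pb$ and $\pc$ of the first factor are the remainders of $\pb$ and $\pc$ modulo the polynomial $\pa$ of that factor. So on the fiber over our divisor, the condition $\pb\equiv\pc\equiv0$ modulo $z^{k'}$ cuts out $Y_{v'}\times(\C^*)^{k-k'}$.

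At a root $\zeta$ of $z^{k-k'}+1$, the equation $\pb(\zeta)=\zeta^{k'}$ fixes the corresponding coordinate in $\C^*$. It also implies that $\pc(\zeta)=-\zeta^{d-k'}=\zeta^{k'}$. Since $\pb$ and $\pc$ have degree less than $k$, these conditions determine them. Therefore $Y'$ is the product of $Y_{v'}$ with a point. The other factors are smooth, so this identification respects the intersection complexes, and $[Y']=[Y_{v'}]$.
\end{proof}

\begin{corollary}
\label{symmetry}
Extend $c_\lambda(v)$ and $m_v$ by zero to the whole root lattice.
\begin{enumerate}
\item The series $\sum_vc_\lambda(v)e^{\lambda-v}$ is invariant under $s_i$.
\item We have $m_{s_iv}=m_v$ for $v\notin\Z\alpha_i$. Moreover $m_{\alpha_i}=1$, and $m_{k\alpha_i}=0$ for $k>1$.
\end{enumerate}
\end{corollary}
\begin{proof}
At each point of $Z^\lambda_v\setminus Y_v$, some function of weight $\pm\alpha_i$ is nonzero. So the $i$-th factor of $(\C^*)^I$ acts on this set with finite stabilizers, and Lemma \ref{torus} gives
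\[[Z^\lambda_v]\equiv[Y_v]\pmod{q-1}.\]
Part (1) follows from \eqref{integers} and Proposition \ref{reflection}.

Now let $\lambda=0$, and suppose that $v_{i'}>0$ for some $i'\neq i$. Because $u^{\nu_1}$ is a unit of weight $v$, the product of the factors indexed by $i$ and $i'$ acts on $Z^0_v\setminus Y_v$ with finite stabilizers. Therefore
\[[Z^0_v]\equiv[Y_v]\pmod{(q-1)^2}.\]
By \eqref{integers} and Proposition \ref{reflection}, the function $v\mapsto\sum_{k\mid v}m_{v/k}$ is $s_i$-invariant away from $\Z\alpha_i$. Since $s_i$ preserves divisibility, M\"obius inversion shows that the same is true of $m_v$.

Finally, $\M^0_{k\alpha_i}$ is the universal centralizer of $GL(k)$ \cite{BFM}. It is smooth, and its central fiber is the centralizer $\C^*\times\C^{k-1}$ of a regular nilpotent element. So \eqref{integers} gives $\sum_{j\mid k}m_{j\alpha_i}=1$ for every $k\geq1$, which proves the last assertion.
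\end{proof}

\subsection{The $q$-analogue of weight multiplicity}

\begin{theorem}
\label{main}
Let $\mathfrak g$ be a symmetric Kac--Moody algebra, let $\lambda$ be a dominant integral weight, and let $\mu=\lambda-v\leq\lambda$. Then
\[[\M^\lambda_v]=q^{|v|}K_{\lambda\mu}(q).\]
If $\mu$ is a dominant weight of $V_\lambda$, then $\M^\lambda_v$ is a cone, and $\IH^*(\M^\lambda_v)$ is the stalk of the intersection complex at its vertex. It vanishes in odd degrees, and
\[\sum_j\dim\IH^{2j}(\M^\lambda_v)\,q^{|v|-j}=K_{\lambda\mu}(q).\]
\end{theorem}
\begin{proof}
Let $\mathbf R_\lambda$ be the value of $\mathbf P_\lambda$ at $t=0$. By Proposition \ref{product},
\begin{equation}
\label{constant}
\mathbf R_\lambda=\Big(\sum_vc_\lambda(v)e^{-v}\Big)\prod_{v\neq0}(1-e^{-v})^{m_v}
\qquad\text{and}\qquad
\mathbf P_\lambda=\mathbf R_\lambda\prod_{v\neq0}(1-qe^{-v})^{-m_v}.
\end{equation}

Fix $i$. The reflection $s_i$ acts on the ring of formal series in the variables $e^{-\alpha_{i'}}$, $i'\neq i$, whose coefficients are Laurent polynomials in $e^{-\alpha_i}$. By Corollary \ref{symmetry}, the series $\sum c_\lambda(v)e^{-v}$ and the product over $v\notin\Z\alpha_i$ of the factors $(1-e^{-v})^{m_v}$ both lie in this ring. The first becomes $s_i$-invariant after multiplication by $e^\lambda$, and the second is $s_i$-invariant. The remaining factor is $1-e^{-\alpha_i}$, and $e^\rho(1-e^{-\alpha_i})$ changes sign under $s_i$. So $e^{\lambda+\rho}\mathbf R_\lambda$ is anti-invariant under $W_{\mathfrak g}$.

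We now argue as in the proof of the Weyl--Kac formula \cite[Section 10.4]{Kac2}. In any $W_{\mathfrak g}$-orbit in the support of $e^{\lambda+\rho}\mathbf R_\lambda$, choose an element $\lambda-v+\rho$ with $|v|$ minimal. It is dominant by minimality, and it is fixed by no $s_i$ by anti-invariance. So $\lambda-v$ is dominant, and Lemma \ref{dominant}(1) forces $v=0$. Since $\mathbf R_\lambda$ has constant term $1$, we obtain
\[e^\lambda\,\mathbf R_\lambda=\sum_{w\in W_{\mathfrak g}}(-1)^{\ell(w)}e^{w(\lambda+\rho)-\rho}.\]
For $\lambda=0$ the left-hand side is $\prod(1-e^{-v})^{m_v}$. By the denominator identity, $m_v$ is the multiplicity of $v$ as a root of $\mathfrak g$. The second formula in \eqref{constant} now becomes
\[e^\lambda\,\mathbf P_\lambda=\sum_\mu K_{\lambda\mu}(q)\,e^\mu,\]
which is the first assertion.

Suppose that $\mu$ is a dominant weight of $V_\lambda$. By Lemma \ref{dominant}(2), the group $\IH^j(\M^\lambda_v)$ is the $j$-th cohomology of the stalk of the intersection complex at the vertex. As a stalk it has weights at most $j$, and as the cohomology of a pure complex it has weights at least $j$. So it is pure of weight $j$, and Poincar\'e duality gives
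\[[\M^\lambda_v]=\sum_j(-1)^j\dim\IH^j(\M^\lambda_v)\;t^{4|v|-j}.\]
Comparing this with $q^{|v|}K_{\lambda\mu}(q)$ completes the proof.
\end{proof}

\begin{corollary}
Let $\mathfrak g$ be a symmetric Kac--Moody algebra and let $\mu$ be a dominant weight of $V_\lambda$. Then $K_{\lambda\mu}(q)$ has nonnegative coefficients.
\end{corollary}

\begin{remark}
In affine type $A$ the varieties $\M^\lambda_v$ with $\mu$ dominant are quiver varieties \cite{NT}, and they are the slices in the Uhlenbeck spaces for the special linear group which appear in \cite{BF}. In affine types $D$ and $E$, Theorem \ref{main} is a statement about Coulomb branches, and we do not address their expected identification with the Uhlenbeck slices. We also do not treat symmetrizable algebras which are not symmetric.
\end{remark}

\end{document}
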